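\documentclass{amsproc}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\SSS}{{\mathcal S}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Mean}{\overline{\rm M}}

\begin{document}
\title[Ratner's theorems for closed sets]
{Ratner's theorems for closed subsets of homogeneous spaces}
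\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that under a unipotent flow on a homogeneous space of finite volume,
any closed set is approximated in the mean by a bounded number of its points.
As a result every closed set is equidistributed in the space of closed sets,
and the ergodic invariant random closed sets are algebraic. We also determine
the IC-rigid unipotent flows.
\end{abstract}

\maketitle

\section{Introduction}

In 1991, M. Ratner \cite{R1,R2} classified the ergodic invariant measures of
unipotent flows, and proved that every orbit is equidistributed with respect to
one of them. Recently B. Kra and S. Schmieding \cite{KS1} began a systematic
study of invariant measures for the motion of compact sets, in place of points.
We study this motion in Ratner's setting.

\begin{assumption}\label{ass}
$G$ is a connected Lie group, $\Gamma$ a lattice of $G$, $X=G/\Gamma$, and
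$U=\{u_t\}$ a nontrivial unipotent one parameter subgroup of $G$.
\end{assumption}

Here unipotent means that each $\Ad(u_t)$ is unipotent. Fix a metric $d\leq1$
on the one point compactification $X\cup\{\infty\}$. (If $X$ is compact,
$\infty$ is an isolated point.) For subsets $A$ and $B$ of $X$, let $D(A,B)$ be
the Hausdorff distance between $A\cup\{\infty\}$ and $B\cup\{\infty\}$. Then
$D$ makes the set $\CC(X)$ of closed subsets of $X$ a compact metric space, on
which $U$ induces a continuous flow. An invariant Borel probability measure of
this flow is called an {\em invariant random closed set}.

Some closed sets keep their shape under the flow. Let $H$ be a closed connected
subgroup of $G$ normalized by $U$, and $Hy$ a closed orbit of finite volume.
Let $C$ be a compact subset of $G$ such that
\begin{equation}\label{block}
u_t^{-1}c^{-1}u_tc\in H,\ \ \ \forall c\in C,\ \forall t\in\R.
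\end{equation}
Then $u_t(CHy)=CH(u_ty)$. We call such a set $CHy$ a {\em block}. The simplest
blocks are $X$ itself, and the sets $\{u_ty\mid t\in I\}$ with $I\subset\R$
compact. Denote by $\SSS$ the family of finite unions of sets of the latter
kind. When $X$ is compact, the flow is said to be {\em IC-rigid} if every
invariant random closed set is carried by $\SSS\cup\{X\}$. This notion was
introduced in \cite{KS1} for discrete groups, and adapted to flows in
\cite{KKL}. These works leave the following open.

\begin{question}\label{question}
What are the invariant random closed sets of a unipotent flow? In particular,
which unipotent flows are IC-rigid?
\end{question}

The following results bear on this question.

\medskip\noindent
(A) If $\Gamma$ is a maximal nonarithmetic cocompact lattice of $PSL(2,\R)$,
then the horocycle flow is IC-rigid (Kanigowski, Kasprzak and Lorenzo-Laguno
\cite{KKL}). The proof rests on the fact that these flows have minimal
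self-joinings \cite{R0}, which is not true for the other lattices.

\medskip\noindent
(B) A subgroup of $SL(n,\Z)$, $n\geq2$, which is irreducible on $\R^n$ and has
Zariski connected Zariski closure acts IC-rigidly on the torus \cite{KS2}. See
also \cite{FS} for actions of countable groups on homogeneous spaces. These
results go back to Glasner's theorem on dilations of infinite subsets of the
circle \cite{G}.

\medskip\noindent
(C) In general, closed sets can move in a much wilder way than points. There is
a minimal homeomorphism of zero entropy whose action on closed sets has a
minimal subsystem of positive entropy \cite{GW}.

\medskip
For a bounded measurable function $h$ on $\R$, put
$$
\Mean\,h(t)=\limsup_{T\to\infty}\frac1T\int_0^Th(t)\,dt.
$$
Our main theorem says that under a unipotent flow, an arbitrary set moves like
a finite set of bounded size.

\begin{theorem}\label{main}
For any $\varepsilon>0$, there is $N=N(X,d,\varepsilon)$ with the following
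property. For any unipotent one parameter subgroup $\{u_t\}$ of $G$ and any
subset $K$ of $X$, there is a subset $E\subset K$ of at most $N$ points such
that
$$
\Mean\,D(u_tK,u_tE)\leq\varepsilon.
$$
\end{theorem}

No regularity is required of $K$, and neither compactness of $X$ nor ergodicity
of the flow is assumed. As in \cite{KKL}, we study a set through the joinings
formed by its points. In our generality there are many joinings, and we control
them by Ratner's countability theorem and the theorem of Mozes and Shah
\cite{MS}. The proof is by compactness, and gives no explicit value of $N$.

To state the answer to Question \ref{question}, let $U$ act diagonally on
$Z=X^{\N}$. By Ratner's theorem applied to each $X^m$, the orbit of any
$x\in Z$ is equidistributed with respect to an ergodic measure $\mu_x$, whose
projection to each $X^m$ is the invariant measure on a closed orbit of a
subgroup of $G^m$. Define
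$$
\Phi:Z\to\CC(X),\ \ \ \Phi(z)=\Cl\{z_1,z_2,\ldots\}.
$$

\begin{theorem}\label{classification}
Under Assumption \ref{ass}, the following hold.

{\rm(1)} Let $K$ be any nonempty closed subset of $X$, and $x\in Z$ any
sequence dense in $K$. Then for any continuous function $\psi$ on $\CC(X)$,
$$
\lim_{T\to\infty}\frac1T\int_0^T\psi(u_tK)\,dt=\int_Z\psi(\Phi(z))\,d\mu_x(z).
$$

{\rm(2)} The ergodic invariant random closed sets, other than the point mass at
the empty set, are exactly the measures $\Phi_*\mu_x$, $x\in Z$.

{\rm(3)} For any $x\in Z$ and $\mu_x$-almost every $z$, the set $\Phi(z)$ is a
countable union of blocks.
\end{theorem}

Finite unions do not suffice in (3), as a sequence of periodic horocycles
tending to a cusp shows. The theorem excludes the phenomenon (C).

\begin{corollary}\label{entropy}
Any minimal set of the flow on $\CC(X)$ is uniquely ergodic. If $X$ is compact,
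the flow on $\CC(X)$ has zero topological entropy.
\end{corollary}

For simple groups, we have an analogue of Glasner's theorem.

\begin{theorem}\label{simple}
Assume that the Lie algebra of $G$ is simple, and let $K\in\CC(X)$. Then either
$\Mean\,D(u_tK,X)=0$, or the points of $K$ with dense $U$-orbit are contained
in finitely many sets $Cy$, where $y\in X$ and $C$ is a compact subset of the
centralizer of $U$.
\end{theorem}

This settles the second half of Question \ref{question}.

\begin{corollary}\label{IC}
Assume that $X$ is compact. Then the flow $U$ is IC-rigid if and only if the
Lie algebra of $G$ is $\mathfrak{sl}(2,\R)$ or $\R$.
\end{corollary}

In particular (A) holds for all cocompact lattices, arithmetic or not.

\section{Proof of Theorem \ref{main}}

We shall choose points of $K$ one after another, each improving the
approximation as much as possible, and pass to a limit in which no single
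further point improves it. The difficulty is that uncountably many negligible
improvements might add up. We overcome it by showing that the ways of joining
one more point to the chosen ones fall into countably many continuous families.

Let us begin with the results we quote. Let $Y=X^m=G^m/\Gamma^m$. Denote by
$Q(Y)$ the set of probability measures on $Y$ which are invariant and ergodic
under some unipotent one parameter subgroup of $G^m$, possibly trivial. For
$\lambda\in Q(Y)$, let $L(\lambda)$ be the identity component of the stabilizer
of $\lambda$ in $G^m$. Convergence of probability measures is always tested
against bounded continuous functions.

\medskip\noindent
(F1) The support of any $\lambda\in Q(Y)$ is a single orbit of $L(\lambda)$
\cite{R1}.

\medskip\noindent
(F2) The forward orbit of any point of $Y$ under a unipotent one parameter
subgroup is equidistributed with respect to an ergodic probability measure,
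whose support is the closure of the orbit \cite{R2}. We call this measure the
{\em limit distribution} of the point.

\medskip\noindent
(F3) A given point of $Y$ belongs to the supports of only countably many
measures in $Q(Y)$ (Theorem 1.1, \cite{R1}).

\medskip\noindent
(F4) Given a compact set $S\subset Y$ and $\eta>0$, there is a compact set
$S'\subset Y$ such that any orbit of any unipotent one parameter subgroup which
starts in $S$ spends at least the proportion $1-\eta$ of each time interval
$[0,T]$ in $S'$ (Theorem 6.1, \cite{DM}).

\medskip\noindent
(F5) If $\lambda_k\in Q(Y)$ converge to a probability measure $\lambda$, then
$\lambda\in Q(Y)$, and there are $g_k\to e$ in $G^m$ such that
$\supp\lambda_k\subset g_k\supp\lambda$ for all large $k$ (Theorem 1.1,
Corollary 1.1 and Lemma 2.3, \cite{MS}).

\medskip
By (F1), $\supp\lambda$ is a connected, properly embedded submanifold. Since
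$G^m$ acts locally freely on $Y$, a connected Lie subgroup is determined by the
tangent space of one of its orbits at one point. In particular
$\lambda\in Q(Y)$ is determined by its support. Notice also that the classes
$Q$ are preserved by translations and by coordinate projections.

For $z\in Z$, write $z^m=(z_1,\ldots,z_m)$. For a probability measure $\mu$ on
$Z$ (resp.\ $\lambda$ on $Z\times X$), denote by $\mu^m$ (resp.\ $\lambda^m$)
its projection to $X^m$ (resp.\ $X^m\times X$). Call the measure
{\em admissible} if all these projections belong to $Q$. A point lies in the
support of the measure if and only if all its truncations lie in the supports
of the projections. By (F2), any point of $Z$ or $Z\times X$ has an admissible
limit distribution under the diagonal action of a unipotent one parameter
subgroup of $G$, and its orbit lies in the support.

\begin{lemma}\label{compact}
Let $\lambda_k$ be admissible measures on $Z$ or on $Z\times X$. Assume that
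for each coordinate, there is a compact subset of $X$ which meets the support
of the corresponding marginal of every $\lambda_k$. Then a subsequence
converges to an admissible measure $\lambda$. If moreover
$p_k\in\supp\lambda_k$ and $p_k\to p$, then $p\in\supp\lambda$.
\end{lemma}

{\sc Proof}. Each marginal is ergodic for a unipotent flow, so its
equidistributed points are dense in its support. Applying (F4) to a compact
neighbourhood of the given compact set, we see that the marginals in each
coordinate form a tight family. Hence $\{\lambda_k\}$ is tight, and a
subsequence converges to a probability measure $\lambda$. By (F5) for each $m$,
$\lambda$ is admissible and the $m$-th truncation of $p$ belongs to
$\supp\lambda^m$. \qed

\medskip
For a measure $\lambda$ on $X^m\times X$ or on $Z\times X$, denote the fibers
of its support by
$$
F_\lambda(z)=\{y\in X\mid (z,y)\in\supp\lambda\}.
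$$

\begin{lemma}\label{fiber}
Let $\lambda\in Q(X^m\times X)$, and let $\mu$ be its projection to $X^m$. Let
$H$ be the identity component of $\{h\in G\mid (e,h)\in L(\lambda)\}$. Then
$L(\lambda)$ projects onto $L(\mu)$. There is $n\geq1$ such that for every
$z\in\supp\mu$, the fiber $F_\lambda(z)$ consists of exactly $n$ closed
$H$-orbits of finite volume. Moreover
\begin{equation}\label{disint}
\lambda=\int\delta_z\otimes\sigma_z\,d\mu(z),
\end{equation}
where $\sigma_z$ is the $H$-invariant measure which gives mass $1/n$ to each of
these orbits.
\end{lemma}

{\sc Proof}. Put $L=L(\lambda)$ and fix $(z,y)\in\supp\lambda$. The projection
$L'$ of $L$ to $G^m$ is connected and preserves $\mu$, so $L'\subset L(\mu)$.
The orbit $L'z$ has full measure for $\mu$, which is a smooth measure on the
manifold $L(\mu)z$. Hence $\dim L'=\dim L(\mu)$, that is, $L'=L(\mu)$.

Thus the projection $\supp\lambda\to\supp\mu$ is the fibration
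$L/\Delta\to L/M$, where $\Delta$ and $M$ are the stabilizers in $L$ of $(z,y)$
and of $z$. The stabilizer of $z$ in $G^m$ is discrete, so the identity
component of $M$ is $\{e\}\times H$. Since $\Delta$ is a lattice of $L$, the
fiber $M/\Delta$ has an $M$-invariant probability measure (Lemma 1.6,
\cite{Rag}). By the uniqueness of the invariant measure on $L/\Delta$,
$\lambda$ is the integral of its translates. The components of $M/\Delta$ are
$H$-orbits, and $M$ permutes them transitively. So they have the same positive
mass, and are finite in number. Finally $\{e\}\times H$ is normal in $L$, and
$L$ permutes the fibers transitively. So this description holds for every
fiber, with the same $n$. \qed

\medskip
Now fix an admissible measure $\mu$ on $Z$. By an {\em extension} of $\mu$, we
mean an admissible measure $\lambda$ on $Z\times X$ which projects to $\mu$.
Let $H_m$ and $n_m$ be given by Lemma \ref{fiber} for $\lambda^m$. For any
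$z\in\supp\mu$, we have
$$
F_{\lambda^{m+1}}(z^{m+1})\subset F_{\lambda^m}(z^m),
$$
and both sets are properly embedded submanifolds. Hence
$\dim H_{m+1}\leq\dim H_m$. If the dimensions are equal, the first set is a
union of components of the second, and $n_{m+1}\leq n_m$. Therefore the pair
$(\dim H_m,n_m)$ is constant from some $m=m(\lambda)$ on. From then on the
fibers do not change, and so neither do the groups $H_m$ nor the measures
$\sigma_{z^m}$. A measure on $Z\times X$ is determined by its projections to
the spaces $X^m\times X$, so we obtain:

\medskip\noindent
($*$) \ For $m=m(\lambda)$ and every $z\in\supp\mu$, we have
$F_\lambda(z)=F_{\lambda^m}(z^m)$. The formula (\ref{disint}) holds for
$\lambda$, with $\sigma_z=\sigma_{z^m}$, a measure whose support is
$F_\lambda(z)$.

\medskip
The group $G$ acts on the set of extensions of $\mu$ by translating the last
coordinate. We write $c\lambda$ for this action, so that
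$F_{c\lambda}(z)=cF_\lambda(z)$. Fix $a\in\supp\mu$ and $o\in X$. Since
$F_\lambda(a)$ is nonempty, each $G$-orbit contains an extension $\lambda$ with
$(a,o)\in\supp\lambda$. By ($*$), such an extension is determined by the
integer $m=m(\lambda)$ and the measure $\lambda^m$, whose support contains
$(a^m,o)$. So (F3) shows:

\medskip\noindent
($*$$*$) \ The extensions of $\mu$ form countably many $G$-orbits.

\medskip
This allows us to use one null set for all extensions at once.

\begin{lemma}\label{key}
Let $A\subset Z\times X$ be a Borel set whose fibers $A_z\subset X$ are closed.
Then for $\mu$-almost every $z$, the inclusion $F_\lambda(z)\subset A_z$ holds
simultaneously for all extensions $\lambda$ of $\mu$ such that $\lambda(A)=1$.
\end{lemma}

{\sc Proof}. First consider one extension $\lambda$ with $\lambda(A)=1$. By
($*$), we have $\sigma_z(A_z)=1$ for almost every $z$, and then
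$F_\lambda(z)\subset A_z$ because $A_z$ is closed.

By ($*$$*$), it remains to treat one orbit $G\lambda$. Let
$C=\{c\in G\mid(c\lambda)(A)=1\}$, and let $C_0$ be a countable dense subset of
$C$. For almost every $z$, we have $cF_\lambda(z)\subset A_z$ for all
$c\in C_0$. Since $A_z$ is closed, the same is true for all $c\in C$. \qed

\medskip
We first prove the theorem for a single test function. For a function
$f:X\to[0,1]$ and a subset $K\subset X$, write $f[K]=\sup_{y\in K}f(y)$, with
$f[\emptyset]=0$.

\begin{proposition}\label{sup}
Let $f:X\to[0,1]$ be continuous with compact support, and let $\varepsilon>0$.
There is $N$ such that for any unipotent one parameter subgroup $\{u_t\}$ and
any $K\subset X$, some subset $E\subset K$ of at most $N$ points satisfies
$$
\Mean\,\bigl(f[u_tK]-f[u_tE]\bigr)\leq\varepsilon.
$$
\end{proposition}

{\sc Proof}. Suppose not. Then for each $k$ there are a unipotent subgroup
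$\{u^k_t\}$ and a set $K_k$ such that
\begin{equation}\label{fail}
\Mean\,\bigl(f[u^k_tK_k]-f[u^k_tE]\bigr)>\varepsilon,\ \ \
\forall E\subset K_k\ \mbox{ with }\ \#E\leq k.
\end{equation}
Discarding points which contribute nothing, we may assume that the orbit of
every point of $K_k$ meets $\supp f$. Then Lemma \ref{compact} applies to all
the limit distributions below. Notice that $K_k\neq\emptyset$ by (\ref{fail}).

For a finite set $E\subset K_k$, let $w_k(E)$ be the mean of $f[u^k_tE]$. It is
a true limit by (F2). Choose $x_{k,1}\in K_k$ arbitrarily, and then
$x_{k,2},x_{k,3},\ldots\in K_k$, with repetitions allowed, so that for each
$m\geq1$,
$$
w_k(\{x_{k,1},\ldots,x_{k,m},y\})\leq
w_k(\{x_{k,1},\ldots,x_{k,m+1}\})+1/k,\ \ \ \forall y\in K_k.
$$
Put $x_k=(x_{k,1},x_{k,2},\ldots)\in Z$. Let $\mu_k$ be the limit distribution
of $x_k$ under $u^k_t$, and for $y\in K_k$, let $\lambda_{k,y}$ be that of
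$(x_k,y)$. Passing to a subsequence, we may assume that $\mu_k$ converges to an
admissible measure $\mu$. Define functions on $Z$ by
$$
\phi_m(z)=\max_{i\leq m}f(z_i),\ \ \ \ \phi(z)=\sup_if(z_i).
$$
Our choice of the points says that for all $m\geq 1$ and $y\in K_k$,
\begin{equation}\label{greedy}
\int\max\{\phi_m(z),f(y')\}\,d\lambda_{k,y}(z,y')\leq\int\phi_{m+1}\,d\mu_k+1/k.
\end{equation}

Consider the Borel set with closed fibers
$$
A=\{(z,y)\in Z\times X\mid f(y)\leq\phi(z)\}.
$$
Let $\lambda$ be the limit of any convergent sequence $\lambda_{k_j,y_j}$, with
$k_j\to\infty$ and $y_j\in K_{k_j}$. It is an extension of $\mu$. Letting first
$j\to\infty$ and then $m\to\infty$ in (\ref{greedy}), we get
$\int\max\{\phi(z),f(y)\}\,d\lambda\leq\int\phi\,d\mu$. That is,
$\lambda(A)=1$. So by Lemma \ref{key}:

\medskip\noindent
($*$$*$$*$) \ For $\mu$-almost every $z$, we have $f(y)\leq\phi(z)$ whenever
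$(z,y)$ lies in the support of one of these limits $\lambda$.

\medskip
Now fix $m$, and define
$$
T_k=\{t\geq0\mid f[u^k_tK_k]>\phi_m(u^k_tx_k)+\varepsilon/2\},\ \ \ \
B_k=\{u^k_tx_k\mid t\in T_k\}.
$$
For $k\geq m$, the set $T_k$ has upper density at least $\varepsilon/2$ by
(\ref{fail}). Hence $\mu_k(\Cl(B_k))\geq\varepsilon/2$. Since $\mu_k\to\mu$,
the closed set
$$
B=\bigcap_n\Cl\Bigl(\bigcup_{k\geq n}B_k\Bigr)
$$
satisfies $\mu(B)\geq\varepsilon/2$.

Let $z\in B$. There are $k_j\to\infty$, $t_j\in T_{k_j}$ and $y_j\in K_{k_j}$
such that
$$
u^{k_j}_{t_j}x_{k_j}\to z,\ \ \ \
f(u^{k_j}_{t_j}y_j)>\phi_m(u^{k_j}_{t_j}x_{k_j})+\varepsilon/2.
$$
The points $u^{k_j}_{t_j}y_j$ lie in $\supp f$, so we may assume that they
converge to a point $y$. Then $f(y)\geq\phi_m(z)+\varepsilon/2$. On the other
hand, $u^{k_j}_{t_j}(x_{k_j},y_j)$ belongs to $\supp\lambda_{k_j,y_j}$. By
Lemma \ref{compact}, $(z,y)$ lies in the support of a subsequential limit of
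$\lambda_{k_j,y_j}$. So ($*$$*$$*$) gives
$\phi(z)\geq\phi_m(z)+\varepsilon/2$ for almost every $z\in B$. We have shown
that
$$
\mu\{\phi\geq\phi_m+\varepsilon/2\}\geq\varepsilon/2
$$
for every $m$. This is impossible, since $\phi_m\to\phi$ pointwise. \qed

\medskip
It remains to deduce Theorem \ref{main}. Cover the compact set
$\{y\in X\mid d(y,\infty)\geq\varepsilon\}$ by open balls
$B(p_i,\varepsilon/4)$, $1\leq i\leq r$, with centers in this set. Choose
continuous functions $f_i:X\to[0,1]$ equal to $1$ on $B(p_i,\varepsilon/4)$ and
to $0$ outside $B(p_i,\varepsilon/2)$. They have compact supports. If
$E\subset K$ and $D(K,E)>\varepsilon$, then some point of $K$ is at distance
more than $\varepsilon$ from $E\cup\{\infty\}$, and so $f_i[K]=1$ and
$f_i[E]=0$ for some $i$. Hence for any $E\subset K\subset X$,
\begin{equation}\label{test}
D(K,E)\leq\varepsilon+\sum_{i=1}^r\bigl(f_i[K]-f_i[E]\bigr).
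\end{equation}
Apply Proposition \ref{sup} to each $f_i$, with $\varepsilon/r$ in place of
$\varepsilon$, and let $E$ be the union of the $r$ finite sets obtained. Its
size is bounded independently of $K$ and $\{u_t\}$, and
$\Mean\,D(u_tK,u_tE)\leq2\varepsilon$ by (\ref{test}). Since $\varepsilon$ is
arbitrary, Theorem \ref{main} follows.

\section{Invariant random closed sets}

In this section we prove Theorem \ref{classification} and Corollary
\ref{entropy}.

\medskip
{\sc Proof of Theorem \ref{classification}}. (1) The maps
$\Phi_m(z)=\{z_1,\ldots,z_m\}$ from $Z$ to $\CC(X)$ are continuous and
equivariant, and converge pointwise to $\Phi$. So $\Phi$ is Borel and
equivariant. Apply Theorem \ref{main} to the set $\{x_1,x_2,\ldots\}$, whose
closure is $K$. The finite set $E$ obtained satisfies
$E\subset\Phi_m(x)\subset K$ for all large $m$. Hence
\begin{equation}\label{approx}
\lim_{m\to\infty}\Mean\,D(u_tK,\Phi_m(u_tx))=0.
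\end{equation}
We may assume that $\psi$ is Lipschitz, since such functions are uniformly
dense. The time averages of $\psi(\Phi_m(u_tx))$ converge to
$\int\psi\circ\Phi_m\,d\mu_x$, and this tends to $\int\psi\circ\Phi\,d\mu_x$ as
$m\to\infty$. Together with (\ref{approx}), this proves (1).

(2) The measure $\mu_x$ is ergodic because all the $\mu_x^m$ are, and hence so
is $\Phi_*\mu_x$. Conversely let $\nu$ be ergodic, and not the point mass at
the fixed point $\emptyset$. By the ergodic theorem, the orbit of some nonempty
$K\in\CC(X)$ is equidistributed with respect to $\nu$. Then $\nu=\Phi_*\mu_x$
by (1).

(3) Put $\mu=\mu_x$ and $A=\{(z,y)\mid y\in\Phi(z)\}$. This is a Borel set with
closed fibers. Let $\LL$ be the set of $U$-invariant extensions $\lambda$ of
$\mu$ such that $\lambda(A)=1$. We claim that for $\mu$-almost every $z$,
\begin{equation}\label{union}
\Phi(z)=\bigcup_{\lambda\in\LL}F_\lambda(z).
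\end{equation}
The right side is contained in the left by Lemma \ref{key}. For the converse,
let $\lambda_j$ be the image of $\mu$ by $z\mapsto(z,z_j)$. It is the limit
distribution of $(x,x_j)$, and belongs to $\LL$. Let $z\in\supp\mu$ and
$y\in\Phi(z)$, say $y=\lim_kz_{j_k}$. Since $(z,z_{j_k})\in\supp\lambda_{j_k}$,
Lemma \ref{compact} shows that a subsequence of $\lambda_{j_k}$ converges to a
$U$-invariant extension $\lambda$ with $y\in F_\lambda(z)$. Given $\eta>0$,
Lusin's theorem yields a compact set $P\subset Z$ with $\mu(P)>1-\eta$ on which
$\Phi$ is continuous. Then $A\cap(P\times X)$ is closed, and has measure
$\mu(P)$ for every $\lambda_j$. Hence $\lambda(A)>1-\eta$. Thus
$\lambda\in\LL$, and (\ref{union}) is proved.

By ($*$$*$), there are countably many $\kappa_i\in\LL$ such that
$\LL\subset\bigcup_iG\kappa_i$. Let $C_i$ be the closure of
$\{c\in G\mid c\kappa_i\in\LL\}$. Since $\Phi(z)$ is closed, (\ref{union})
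becomes
$$
\Phi(z)=\bigcup_iC_iF_{\kappa_i}(z).
$$
Fix $i$, put $m=m(\kappa_i)$ and $L=L(\kappa_i^m)$, and let $H$ be the group
given by Lemma \ref{fiber} for $\kappa_i^m$. By ($*$), $F_{\kappa_i}(z)$ is a
finite union of closed $H$-orbits of finite volume. Since $\kappa_i$ is
$U$-invariant, $L$ contains the one parameter subgroup $(u_t,\ldots,u_t,u_t)$.
So $U$ normalizes $H$. If $c\kappa_i$ is also $U$-invariant, then $L$ contains
$(u_t,\ldots,u_t,c^{-1}u_tc)$ as well, and therefore
\begin{equation}\label{comm}
(e,\ldots,e,u_t^{-1}c^{-1}u_tc)\in L,\ \ \ \forall t\in\R.
\end{equation}
This is a continuous path through the identity, so
$u_t^{-1}c^{-1}u_tc\in H$. The latter condition is closed in $c$, and so
(\ref{block}) holds for $C_i$. As $C_i$ is a countable union of compact sets,
$C_iF_{\kappa_i}(z)$ is a countable union of blocks. \qed

\medskip
{\sc Proof of Corollary \ref{entropy}}. Let $\psi$ be a continuous function on
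$\CC(X)$. By (1), its time averages converge at every point to an invariant
function $\psi^*$. By Baire's theorem, the restriction of $\psi^*$ to a minimal
set has a point of continuity. Every orbit in the minimal set comes arbitrarily
close to this point, so $\psi^*$ is constant there. Since $\psi$ is arbitrary,
the minimal set is uniquely ergodic.

If $X$ is compact, the diagonal flow on $X^m$ has zero topological entropy
\cite{B}. Hence each $\mu_x$ has zero entropy, and so does its factor
$\Phi_*\mu_x$. The second assertion follows from (2) and the variational
principle. \qed

\section{Simple groups and horocycle flows}

Finally we prove Theorem \ref{simple} and Corollary \ref{IC}. We look for many
points of $K$ which are nearly independent in pairs, and conclude by a second
moment estimate, as is customary for theorems of Glasner type \cite{G,AP}.

\medskip
{\sc Proof of Theorem \ref{simple}}. Let $\vol$ be the $G$-invariant
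probability measure on $X$. By (F1) and (F2), it is the limit distribution of
any point with dense orbit. Let $\JJ$ be the set of $U$-invariant measures in
$Q(X\times X)$ with both marginals equal to $\vol$. It is tight, and so is
compact by (F5). If $x$ and $y$ have dense orbits, the limit distribution
$\lambda(x,y)$ of $(x,y)$ belongs to $\JJ$.

Let $\lambda\in\JJ$. By Lemma \ref{fiber}, $L(\lambda)$ projects onto each
factor $G$. So the group $H$ of that lemma is normal in $G$, and is either $G$
or trivial. In the first case $\lambda=\vol\otimes\vol$. In the second case the
fibers $F_\lambda(x)$ are finite, and $\dim\supp\lambda=\dim G$.

Fix a compact neighbourhood $C$ of $e$ in the centralizer of $U$. We claim that
in the second case, $\{c\lambda\mid c\in C\}$ contains a neighbourhood of
$\lambda$ in $\JJ$. Indeed let $\lambda_k\to\lambda$ in $\JJ$. By (F5),
$\supp\lambda_k\subset g_k\supp\lambda$ for large $k$, where $g_k\to e$. Both
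sides are connected, properly embedded submanifolds, and the left side has
dimension at least $\dim G$. So they coincide, and $\lambda_k=g_k\lambda$. The
first projection $L(\lambda)\to G$ is surjective and hence open. Thus we can
write $g_k=(e,c_k)l_k$ with $l_k\in L(\lambda)$ and $c_k\to e$. Then
$\lambda_k=c_k\lambda$. Both $\lambda$ and $c_k\lambda$ are $U$-invariant and
$H$ is trivial, so $c_k$ commutes with $U$, by the argument of (\ref{comm}).
Hence $c_k\in C$ for large $k$, proving the claim.

Let $f:X\to[0,1]$ be continuous with compact support and $a=\int f\,d\vol>0$.
Given $\eta>0$, consider the compact set
$$
\JJ'=\Bigl\{\lambda\in\JJ\Bigm|\int f(x)f(y)\,d\lambda\geq a^2+\eta\Bigr\}.
$$
It does not contain $\vol\otimes\vol$. By the claim, there are
$\kappa_1,\ldots,\kappa_s\in\JJ'$ such that
$\JJ'\subset\bigcup_iC\kappa_i$. If $x$ and $y$ have dense orbits and
$\lambda(x,y)\in\JJ'$, then
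$$
y\in F_{\lambda(x,y)}(x)\subset\bigcup_{i=1}^sCF_{\kappa_i}(x).
$$
For fixed $x$, the right side is a finite union of sets of the form $Cy'$.

Now assume that the second alternative of the theorem fails. Then for any $n$,
we can choose successively points $x_1,\ldots,x_n\in K$ with dense orbits such
that $\lambda(x_i,x_j)\notin\JJ'$ for $i<j$. Expanding the square, we get
$$
\Mean\,\Bigl(\frac1n\sum_{i=1}^nf(u_tx_i)-a\Bigr)^2\leq\eta+\frac1n.
$$
So the set of $t$ such that $f$ vanishes on $u_tK$ has upper density at most
$a^{-2}(\eta+1/n)$. Since $\eta$, $n$ and $f$ are arbitrary, $u_tK$ meets any
given nonempty open set for a set of times of density one. By (\ref{test})
applied to the pair $u_tK\subset X$, we obtain $\Mean\,D(u_tK,X)=0$. \qed

\medskip
{\sc Proof of Corollary \ref{IC}}. Let $\g$ be the Lie algebra of $G$, and
$\xi\in\g$ the generator of $U$. If $\g=\R$, then $X$ is a single periodic
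orbit and $\SSS=\CC(X)$.

Let $\g=\mathfrak{sl}(2,\R)$. Recall why every orbit is dense. An orbit closure
is a finite volume orbit of a connected group containing $U$. This group is
unimodular, and so is $U$ or $G$. There are no periodic orbits, since any $u_s$
has conjugates arbitrarily close to $e$ and $X$ is compact.

The centralizer of $U$ is the product of $U$ and the discrete center of $G$. So
any closed subset of a finite union of sets $Cy$ as in Theorem \ref{simple}
belongs to $\SSS$. Therefore $\Mean\,D(u_tK,X)=0$ for every $K\notin\SSS$. The
family $\SSS$ is invariant and $\sigma$-compact. Hence for any invariant random
closed set $\nu$, dominated convergence gives
$$
\int_{\CC(X)\setminus\SSS}D(K,X)\,d\nu(K)
=\lim_{T\to\infty}\int_{\CC(X)\setminus\SSS}\frac1T\int_0^TD(u_tK,X)\,dt\,d\nu(K)=0.
$$
That is, $\nu$ is carried by $\SSS\cup\{X\}$.

Conversely assume that the flow is IC-rigid. Suppose that $\xi$ commutes with
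some $\zeta\in\g\setminus\R\xi$, and put
$C=\{\exp(s\xi+s'\zeta)\mid |s|,|s'|\leq\delta\}$. For small $\delta$, every
set $Cy$ is a smoothly embedded 2-disk different from $X$. It has Hausdorff
dimension two, and so is not in $\SSS$. But the image of $\vol$ by
$y\mapsto Cy$ is an invariant random closed set. This contradiction shows that
$\ker\ad\xi=\R\xi$.

If $\g$ is semisimple, then $\xi$ is a nilpotent element of a subalgebra
$\mathfrak s\cong\mathfrak{sl}(2,\R)$, by the Jacobson--Morozov theorem. The
dimension of $\ker\ad\xi$ is the number of irreducible summands of the
$\mathfrak s$-module $\g$. Hence $\g=\mathfrak s$.

Otherwise $\g$ has a nonzero abelian ideal $\mathfrak a$. The nilpotent map
$\ad\xi$ has nontrivial kernel on $\mathfrak a$, so $\xi\in\mathfrak a$. Since
$\mathfrak a$ is abelian, we get $\mathfrak a=\R\xi$. The image of $\ad\xi$
lies in $\mathfrak a$, and so $\dim\g\leq2$. If $\dim\g=2$, then $\g$ is
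nonabelian, and $G$, not being unimodular, has no lattice. Hence $\g=\R$. \qed

\begin{thebibliography}{KKL}

\bibitem[AP]{AP} N. Alon and Y. Peres, {\em Uniform dilations,} Geom. Funct.
Anal. {\bf 2} (1992), 1--28.

\bibitem[B]{B} R. Bowen, {\em Entropy for group endomorphisms and homogeneous
spaces,} Trans. Amer. Math. Soc. {\bf 153} (1971), 401--414.

\bibitem[DM]{DM} S. G. Dani and G. A. Margulis, {\em Limit distributions of
orbits of unipotent flows and values of quadratic forms,} Adv. Soviet Math.
{\bf 16}, Part 1 (1993), 91--137.

\bibitem[FS]{FS} A. Fish and S. Sanadhya, {\em Criterion for Glasner property
and IC-rigidity for actions on homogeneous space,} arXiv:2611.20816.

\bibitem[G]{G} S. Glasner, {\em Almost periodic sets and measures on the
torus,} Israel J. Math. {\bf 32} (1979), 161--172.

\bibitem[GW]{GW} E. Glasner and B. Weiss, {\em Quasi-factors of zero-entropy
systems,} J. Amer. Math. Soc. {\bf 8} (1995), 665--686.

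\bibitem[KKL]{KKL} A. Kanigowski, K. Kasprzak and M. Lorenzo-Laguno,
{\em IC-rigidity for abelian actions,} arXiv:2609.36397.

\bibitem[KS1]{KS1} B. Kra and S. Schmieding, {\em Invariant random compacts,}
arXiv:2605.03993.

\bibitem[KS2]{KS2} B. Kra and S. Schmieding, {\em IC-rigidity and
generalizations of a theorem of Mahler,} arXiv:2611.05607.

\bibitem[MS]{MS} S. Mozes and N. Shah, {\em On the space of ergodic invariant
measures of unipotent flows,} Ergodic Theory Dynam. Systems {\bf 15} (1995),
149--159.

\bibitem[Rag]{Rag} M. S. Raghunathan, {\em Discrete subgroups of Lie groups,}
Springer, 1972.

\bibitem[R0]{R0} M. Ratner, {\em Horocycle flows, joinings and rigidity of
products,} Ann. of Math. {\bf 118} (1983), 277--313.

\bibitem[R1]{R1} M. Ratner, {\em On Raghunathan's measure conjecture,} Ann. of
Math. {\bf 134} (1991), 545--607.

\bibitem[R2]{R2} M. Ratner, {\em Raghunathan's topological conjecture and
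distributions of unipotent flows,} Duke Math. J. {\bf 63} (1991), 235--280.

\end{thebibliography}

\end{document}
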